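# Exact Ising exponents of the quantum linear-zigzag transition for deep transverse wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** Close to the zigzag instability, the transverse motion of a chain of repelling particles is governed by a quantum lattice $\phi^4$ Hamiltonian. Numerical studies place its ground-state transition in the Ising universality class. We prove that the exponents take their Ising values whenever the on-site double well is sufficiently deep, without truncating the local Hilbert space. Critical correlations decay as $r^{-1/4}$, the order parameter vanishes with exponent $1/8$, and the correlation length diverges with exponent $1$. The Rényi entanglement entropies grow logarithmically, with central charge $1/2$.

---

A string of trapped ions or dipoles buckles into a zigzag when its transverse confinement is relaxed [1]. Such strings offer laboratory access to the quantum $\phi^4$ model. Mappings to the transverse-field Ising chain were proposed for electrons in wires [2] and for ions [3]. Silvi, De Chiara, Calarco, Morigi and Montangero tested this picture with the density matrix renormalization group (DMRG) [4], and later numerical and field-theoretic work supports it [5]. These studies cannot exclude a small change of the exponents, or a crossover beyond the simulated lengths.

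Rigorous work on lattice $\phi^4$ models has mainly addressed qualitative properties of the phases [6]. Exact exponents are known for weak finite-range perturbations of the classical planar Ising model. Fermionic renormalization gives their energy correlations [7], finite-size central charge [8] and boundary correlations [9]. Critical bulk spin correlations were obtained recently, for square-symmetric perturbations, by a method that avoids fermions [10]. None of these theorems covers the zigzag Hamiltonian, whose variables are unbounded and whose imaginary time is continuous.

Here we determine the four quantities measured in Ref. [4] for every sufficiently deep, but fixed, double well.

| Quantity | DMRG [4] | Proved here |
|---|---|---|
| $\eta$, anomalous dimension | $0.258\pm0.012$ | $1/4$ |
| $\beta$, order parameter | $0.126\pm0.011$ | $1/8$ |
| $\nu$, correlation length | $1.03\pm0.05$ | $1$ |
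| $c$, central charge | $0.487\pm0.015$ | $1/2$ |

We follow Refs. [7, 9] in tuning counterterms and in separating bulk terms from terms near a defect. The obstacle is that both the order parameter and the entropy create branch points for the fermions [11, 17]. Our main new estimate, Lemma 3, shows that a branch point carries at most one mode that fails to contract under rescaling. A Grassmann monomial cannot contain this mode twice, so every even perturbation near the branch point is irrelevant.

***Model –*** On a ring with an even number $L$ of sites, the Hamiltonian of Ref. [4] is

$$\tilde H=\tfrac12\sum_j\big[\tilde p_j^2+(\tilde\omega^2-\mathcal M_1)\tilde y_j^2+\mathcal M_2(\tilde y_j+\tilde y_{j+1})^2+\mathcal M_3\tilde y_j^4\big],\qquad[\tilde y_j,\tilde p_j]=ig .$$

Set $\tilde y_j=(-1)^j(g^2/\mathcal M_3)^{1/6}q_j$ and measure energy in units of $g^{4/3}\mathcal M_3^{1/3}$. This gives

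$$H=\sum_j\big[H_1(q_j)-Jq_jq_{j+1}\big],\qquad H_1=\tfrac12(-\partial_q^2-\alpha q^2+q^4),\tag{1}$$

with $J=\mathcal M_2(g\mathcal M_3)^{-2/3}$ and $\alpha=(\mathcal M_1-2\mathcal M_2-\tilde\omega^2)(g\mathcal M_3)^{-2/3}$.

Let $G(r)$ be the ground-state expectation of $q_0q_r$. Let $S_n(r)=(1-n)^{-1}\ln\mathrm{Tr}\,\rho_r^n$, where $\rho_r$ is the reduced state of $r$ consecutive sites. Both are taken in any subsequential limit $L\to\infty$. Define the order parameter and correlation length by $M^2=\lim_r G(r)$ and $\xi^{-1}=-\lim_r r^{-1}\ln G(r)$. We write $a\asymp a'$ when $a/a'$ lies between two positive constants.

**Theorem.** *For each integer $n\ge2$ there is $\alpha_n$ such that every $\alpha\ge\alpha_n$ has a critical coupling $J_c>0$ with the following properties. Put $\tau=J/J_c-1$.*

1. *At $\tau=0$, $G(r)\asymp r^{-1/4}$ for $r\ge1$.*
2. *For small $\tau>0$, $M\asymp\tau^{1/8}$.*
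3. *For small $\tau<0$, $\xi\asymp|\tau|^{-1}$.*
4. *At $\tau=0$, $S_n(r)=\frac1{12}\left(1+\frac1n\right)\ln r+O(1)$.*

*The constants depend only on $\alpha$ and $n$.*

The last statement is the Calabrese–Cardy law [12] with $c=1/2$. The proof starts from three known facts.

**(K1)** The path measure of (1) is ferromagnetic and reflection positive [13]. Hence $\langle q_0q_r\rangle$ increases with $J$ on each ring, and $G(r)$ is the $r$th moment of a positive measure on $[0,1]$.

**(K2)** Let $E_k,e_k$ be the eigenvalues and real eigenfunctions of $H_1$. Put $\delta=E_1-E_0$ and $q_{01}=\langle e_0,qe_1\rangle>0$. As $\alpha\to\infty$, one has $\delta\to0$, $E_2-E_1\to\infty$, $E_0=-\alpha^2/8+O(\sqrt\alpha)$ and $q_{01}^2\sim\alpha/2$ [14].

**(K3)** With Pauli matrices $X,Y,Z$, let $G_m^0(r)=\langle Z_0Z_r\rangle$ in the infinite chain

$$H^0_m=-\sum_j\big[(1-m)X_j+(1+m)Z_jZ_{j+1}\big].$$

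For $m>0$, $G_m^0(r)$ decreases to $[4m/(1+m)^2]^{1/4}$. For $m<0$, it decays at the rate $\ln[(1-m)/(1+m)]$ [15]. If $m\to0^\pm$ and $|m|r$ tends to a positive number, then $r^{1/4}G_m^0(r)$ has a finite positive limit [16].

We fix $n$ and then choose, in this order, a large integer $b$, a small $\mu$, a large $h$, a small $\epsilon$ and a large $\alpha$. Until the last integration, constants $C$ are independent of these choices, and $C_b$ may depend on $b$. We set $\kappa=100$.

***Local basis –*** We separate the lowest doublet from the higher levels without discarding any level. Let $\mathcal K$ be spanned by a vector $|0\rangle$ and the $e_k$ with $k\ge2$. Embed $L^2(\mathbb R)$ in $\mathbb C^2\otimes\mathcal K$ by

$$e_0\mapsto|+\rangle|0\rangle,\qquad e_1\mapsto|-\rangle|0\rangle,\qquad e_k\mapsto|(-1)^k\rangle\,e_k ,$$

where $X|\pm\rangle=\pm|\pm\rangle$. Define $K|0\rangle=0$ and $Ke_k=[(2E_k-E_0-E_1)/\delta+(-1)^k]e_k$. Then $K-X$ represents $2H_1/\delta$ up to a constant. On the complement of $|0\rangle$ we have $K\ge\Lambda:=1/\delta$.

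Let $\hat q$ be the image of $q/q_{01}$, extended by zero. It anticommutes with $X$, so

$$\hat q=Z(1+O_0)+YO_1,\qquad\langle0|O_a|0\rangle=0 .$$

Here $O_0$ is real symmetric and $O_1$ is imaginary antisymmetric. From $q^4\le4(H_1-E_0)+C\alpha^2$ we get $\hat q^4\le C(1+K/\Lambda)$. Operator monotonicity of the fourth root gives

$$\big\|(1+K/\Lambda)^{-1/8}O_a(1+K/\Lambda)^{-1/8}\big\|\le C .\tag{2}$$

Introduce Majorana operators $\psi_{2j}=2^{-1/2}Z_j\prod_{k<j}X_k$ and $\psi_{2j+1}=2^{-1/2}Y_j\prod_{k<j}X_k$. Then

$$\hat q_j\hat q_{j+1}=2i\,[\psi_{2j+1}(1+O_0)-\psi_{2j}O_1]_j\,[\psi_{2j+2}(1+O_0)+\psi_{2j+3}O_1]_{j+1}.\tag{3}$$

Also $H_m^0=\frac12\psi\cdot A\psi$, with

$$A=2(1-m)U_X+2(1+m)U_Z .$$

The involutions $U_X$ and $U_Z$ act as the matrix $Y$ on the index pairs $(2j,2j+1)$ and $(2j+1,2j+2)$, respectively. We write $A_0$ for $A$ at $m=0$.

Put $\lambda=2Jq_{01}^2/\delta$. For small parameters $x_1,x_2$, determine $v$ and $\lambda$ by

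$$v=1-m-x_1+x_2,\qquad v\lambda=1+m+x_1+x_2 .\tag{4}$$

Up to a constant, $2vH/\delta$ is represented by

$$\hat H=H_m^0+v\sum_jK_j-\sum_j\big[(x_2-x_1)X_j+(x_2+x_1)Z_jZ_{j+1}+v\lambda(\hat q_j\hat q_{j+1}-Z_jZ_{j+1})\big].\tag{5}$$

We use antiperiodic Majorana operators in (5). Its unique ground state is still that of (1), for two reasons.

First, a site outside the embedded subspace stays there and is decoupled. It costs more energy than the trial state $e_0$ on that site.

Second, on the embedded subspace, $\hat H$ is the periodic chain in the even sector and has one reversed bond in the odd sector. In the basis of $|q_j|$ and site parities, all terms in the Trotter expansion of $e^{-tH}$ are nonnegative. Reversing a bond only changes their signs. It therefore cannot lower the lowest odd level, which lies strictly above the ground state.

***Fermionic representation –*** Take antiperiodic imaginary time of length $L_t\ge L$. We always send $L_t\to\infty$ first. A *background* is the operator $D=\partial_t+A$, with a jump $\psi_a(0^+)=s\psi_a(0^-)$ on a set $I$ of indices, called the cut. Its two ends are the branch points. For $r\le L/2$ we need three backgrounds.

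- **Flat:** there is no cut, and $\mathcal Z=\mathrm{Tr}\,e^{-L_t\hat H}$.
- **Spin:** $I=\{1,\dots,2r\}$, $s=-1$, and $\mathcal Z=\mathrm{Tr}(e^{-L_t\hat H}\hat q_0\hat q_r)$.
- **Replica:** $m=0$, there are $n$ copies, and $I=\{0,\dots,2r-1\}$. Here $\mathcal Z$ is the trace of the $n$th power of the reduction of $e^{-L_t\hat H}$ to $r$ sites. The matrix $s$ is the signed cyclic shift with eigenvalues $e^{2\pi ik/n}$, $k=-\frac{n-1}2,\dots,\frac{n-1}2$ [17].

A background with a cut is always compared with the flat one having the same number of copies. Let $\mathcal Z^0>0$ be the corresponding trace for $H^0_m$, with $Z$ in place of $\hat q$. By Wick's theorem, its normalized time-ordered moments define the Gaussian Grassmann expectation $\mathbb E$ with covariance $D^{-1}$.

At scale $R$, divide space-time into rectangular *blocks* with sides between $R$ and $2R$. A *leg* at a block is a linear form $f(\psi)$ supported there. Its size is $h\sqrt R\,\|f\|_2$ if $R>1$. At $R=1$ we allow measures, with size $h$ times the total variation.

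A *potential* is an even Grassmann functional without constant term. Write it as $W=\sum_{\mathbf B}W_{\mathbf B}$, where $\mathbf B$ lists the blocks of the legs. Let $|W_{\mathbf B}|$ be the infimum, over representations as sums or integrals of monomials, of the summed products of leg sizes. With $T(\mathbf B)$ the length of a shortest network joining the block centres, set

$$\|W\|=\sup_B\sum_{\mathbf B\ni B}e^{T(\mathbf B)/R}\,|W_{\mathbf B}| .\tag{6}$$

On the plane we also take the supremum over block partitions. The norm $\|W\|_w$ has an extra factor $w(B)$ inside the supremum. Distances are measured in the maximum norm.

**Lemma 1.** *For $x=(x_1,x_2,x_3)$ and $m$ in a fixed neighbourhood of zero,*

$$\mathcal Z/\mathcal Z^0=\mathcal C\;\mathbb E\,e^{V},\qquad V=V_{\rm high}+V_{\rm quad}.$$

*The ratio of the constants $\mathcal C$ with and without the cut tends to $1$ as $L_t\to\infty$. The potential $V_{\rm high}$ is analytic in $(x,m)$ and has norm at most $C\Lambda^{-1/32}$. The potential $V_{\rm quad}$ is quadratic in $\psi$, vanishes at $x=0$, and is polynomial in $(x,m)$ with coefficients of norm $O(h^2)$.*

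*Each term depends only on the background in a connected set, and the bounds survive an extra weight $e^{\kappa\cdot\text{size of the set}}$. The same terms define $V$ on the plane.*

*Proof.* Expand in the bracket of (5), which is infinitesimally form bounded. The estimates below give absolute convergence. Wick's theorem yields $\mathcal Z/\mathcal Z^0=\mathbb E[\mathcal F e^{V_x}]$, where $V_x=-\frac12\psi\cdot(x_1\partial_mA+x_2A_0)\psi$ and $\mathcal F$ is an integral over finite sets of vertices.

By (3), a vertex carries two fields and an operator $O_a$ on one or both of two adjacent sites. In the spin background there is also at most one vertex at each branch point, from $\hat q=(1+O_0+iXO_1)Z$. The coefficient of a configuration is a product of single-site traces over $\mathcal K$.

Between consecutive operators on a site, insert either $|0\rangle\langle0|$ or its complement. In the second case call the interval excited. Every $O_a$ borders an excited interval. By (2), a site trace is bounded by a factor $C$ for each $O_a$, times

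$$(\Lambda t)^{-1/4}e^{-\Lambda t/2}$$

for each excited interval of length $t$. This also holds for complex $v$ near $1$. If a site is always excited, Hölder's inequality for Schatten norms uses a spare factor $e^{-tK/8}$ from each interval. These factors combine to the excited-state trace of $e^{-L_tK/8}$, which is at most $1$ for large $L_t$.

Cut each site's time line into cells of length between $1$ and $2$. Mark the cells that meet a vertex or an excited interval. The weights factorize over connected components $\mathcal Y$ of marked cells. We claim that the weight of $\mathcal Y$ has norm at most $(C\Lambda^{-1/32})^{|\mathcal Y|}$, even with $2h$ in place of $h$.

A marked cell contains an end of a vertex or is excited throughout. It therefore suffices to prove a bound $C^{|\mathcal Y|}$ after giving each $O_a$ the weight $a_*=Ch^2\Lambda^{1/16}$ and replacing $e^{-\Lambda t/2}$ by $e^{-\Lambda t/4}$.

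Apply Cauchy–Schwarz to the products over even and odd sites. Each vertex touches at most one even site, so the integral of the squared even product factorizes. Vertices with no operator on an even site contribute $e^{C|\mathcal Y|}$. Since $t^{-1/2}$ is integrable, a run of $k$ consecutive excited intervals contributes at most

$$(Ca_*^2)^{k+1}(C/\Lambda)^k$$

per cell. The sum over $k\ge1$ is at most $Ca_*^4/\Lambda\le1$. Runs closing around the time circle are exponentially small in $L_t$. The odd sites are treated identically, which proves the claim.

The Kotecký–Preiss expansion [18] applies in the commutative Banach algebra of even functionals. It expresses $\ln\mathcal F$ as a sum over connected clusters with the stated bound. The constant term of $\ln\mathcal F$ is exponentially small in $L_t$.

To introduce $x_3$, let $F$ be convolution in time with a smooth even function of integral one and support in $[-1,1]$, continued across the cut with $s$. For $S=1+x_3F$, the Gaussian change of variables gives

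$$\det S\;\mathbb E[\Phi(\psi)]=\mathbb E\big[\Phi(S\psi)\,e^{-\frac12\psi\cdot(SDS-D)\psi}\big].$$

The operator $SDS-D$ is trace class and has a bounded kernel of finite range. Substituting $S\psi$ at most doubles the weighted leg sizes. In $\ln\det S$, only powers $F^k$ with $k\ge L_t$ see the cut. Apply this identity to $\Phi=\mathcal Fe^{V_x}$. ∎

***Renormalization step –*** We need a version of the standard fermionic tree bound.

**Lemma 2.** *Let $0<\kappa_0\le\frac12$ and $\|W\|\le1$. Suppose that a covariance $\Gamma$ satisfies*

$$\big|\mathrm{Pf}[\sigma_{uv}\Gamma(f_u,f_v)]_{u,v\le2k}\big|\le\gamma^k,\qquad\sum_{B'}e^{2\kappa_0|B-B'|/R}\sup|\Gamma(f_B,f_{B'})|\le\gamma\tag{7}$$

*for all legs of size one, all $B$, and all positive semidefinite $\sigma$ with unit diagonal. If $\gamma$ is small, then*

$$\ln\mathbb E_\Gamma e^{W(\psi+\cdot)}=\sum_Be(B)+W+\mathcal N,\qquad\sup|e|+\|\mathcal N\|'\le C\gamma\|W\| .$$

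*Here $\|\cdot\|'$ is (6) with halved leg sizes and with $\kappa_0T$ in place of $T$. Moreover:*

*(a) The map $W\mapsto(e,\mathcal N)$ has Lipschitz constant $C\gamma$. This also holds with a weight $w$ if $\ln w$ is $\kappa_0/R$-Lipschitz.*

*(b) Terms whose monomials and connecting lines have total length above $T$ gain a factor $e^{-\kappa_0T/R}$.*

*(c) If $\Gamma'$ also satisfies (7), and $\Gamma-\Gamma'$ satisfies its second bound with $\gamma'$, the outputs differ by at most $C\gamma'\|W\|$.*

*Proof.* The Brydges–Battle–Federbush formula [19] writes the truncated expectation of $P$ monomials as a sum over sets of $P-1$ contractions forming a tree. Each term is multiplied by an average of Pfaffians of the form (7) in the other integrated legs. Assign each constant term, in equal shares, to the blocks of the legs of its first monomial.

Sum positions starting from the leaves. By Cayley's formula, a monomial of degree $k$ meeting $d$ lines has combinatorial factor $k!/[(k-d)!(d-1)!]$. Its remaining legs contribute $(\frac12+\sqrt\gamma)^{k-d}$. Charge $64\gamma$ to each line and $1/8$ to each of its ends. The sum over $d$ is then at most $k(3/4)^{k-1}$.

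Order $P$ is thus bounded by $CP(C\gamma)^{P-1}\|W\|^P$. At order one, every term other than $W$ contains a contraction and gains $\gamma$.

Half of the exponential weights remain unused. This proves (b). It also proves (a), on replacing one monomial by a difference and moving $w$ along the tree. For (c), interpolate linearly between the covariances. Expanding the Pfaffian of a sum shows that (7) holds with $2\gamma$. Differentiation singles out one line $\Gamma-\Gamma'$, at a cost polynomial in $P$ and in the degrees. ∎

Let $R_l=b^l$ and $W_0=V$. For the step from $R=R_l$ to $R'=R_{l+1}$, set

$$Q=e^{-R'^2D^*D},\qquad\Gamma=\int_0^{2R'^2}e^{-tD^*D}D^*\,dt .$$

Since $D^{\mathsf T}=-D$, we have $D^{-1}=\Gamma+QD^{-1}Q^{\mathsf T}$. Apply Lemma 2 with $\kappa_0=\kappa/b$ and define

$$W_{l+1}(\psi)=(W_l+\mathcal N)(Q\psi),\qquad\text{so that}\quad\mathbb Ee^{W_l}=e^{\sum_Be_l(B)}\,\mathbb Ee^{W_{l+1}} .\tag{8}$$

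To check the hypotheses, note that $Q$, $R'DQ$ and $\Gamma/R'$ are entries of $f(R'\mathbb D)$, where $\mathbb D=\begin{pmatrix}0&D^*\\D&0\end{pmatrix}$ and $\hat f$ has Gaussian decay. Conjugation by $e^\phi$, with $\mathrm{Lip}\,\phi\le1$, changes $\mathbb D$ by $O(\mathrm{Lip}\,\phi)$. Duhamel's formula for $e^{it\mathbb D}$ then gives the following, for any fixed rate $\kappa'$ and large $b$.

**(L)** These three operators are bounded by $Ce^{-\kappa'd/R'}$ between sets at distance $d$. Their derivatives in $m$ obey the same bound times $R'$. If two backgrounds agree on a ball of radius $d$, the operators agree on the concentric ball of radius $d/2$ up to $Ce^{-\kappa'd/R'}$.

For $l\ge1$, Gram's inequality now gives (7) with $\gamma=C_b/h^2$.

For $l=0$, put $D_\star=\partial_t+2U$, where $U\in\{U_X,U_Z\}$ commutes with the jump. The identity $D\Gamma D-D=-DQ^2$ shows that $D_\star(\Gamma-D_\star^{-1})D_\star$ is bounded, also with exponential weights and after differentiation in $m$. Hence $\Gamma-D_\star^{-1}$ is a Gram kernel on point evaluations. The pointwise form of (L) follows by interpolation.

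The kernel of $D_\star^{-1}$ is $\frac12(\mathrm{sgn}(t-t')+U)e^{-2|t-t'|}$, plus bounded separable boundary terms. By Ref. [20], $k\times k$ determinants of a fixed finite sum of bounded Gram kernels, multiplied by time-ordering indicators, are at most $C^k$. Thus (7) holds with $\gamma=C_b/h^2$ at $l=0$ too.

Finally, (8) extends from polynomials by continuity. Indeed, for $L^2$-normalized legs, a squared Pfaffian of $D^{-1}$ is bounded by the product of its leading singular values, which tend to zero on a finite torus. For point legs, combine this with the bound on $\Gamma$.

***Branch points –*** We now estimate the effect of $Q$ on a leg.

**Lemma 3.** *Let $|m|R'\le1$ and $R'\le L/4$. Under $\psi\mapsto Q\psi$, a leg of size one at $B$ becomes a sum of legs at blocks $B'$ with sizes at most $C\zeta e^{-\kappa'|B-B'|/R'}$, where:*

*(a) $\zeta=b^{-1/2}$ in a flat background;*

*(b) $\zeta=b^{-\theta_1}$ in the replica background, for some $\theta_1(n)>0$;*

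*(c) $\zeta=b^{-1/6}$ in the spin background with $r\ge100R'$, after removing multiples of two fixed linear forms $\Theta_1,\Theta_2$. These multiples obey the bound with $\zeta=\sqrt{\ln b}$. Each occurs only if $B$ is within $4R'$ of the corresponding branch point.*

*Proof.* Part (a) is the heat kernel bound for $-\partial_t^2+A^2$.

For the other parts put $\|\psi\|_*=\|\psi\|+R'\|D\psi\|$, so that $\|Q\phi\|_*\le C\|\phi\|$. Let $\|\psi\|_B$ be the $L^2$ norm on $B$, or the supremum norm if $R=1$. A bound $\|\psi\|_B\le Cb^{-a}\|\psi\|_*$ gives leg sizes $Cb^{1/2-a}$. Taking a geometric mean with (L) adds the exponential decay at an arbitrarily small loss in $a$.

**(b)** Work in a sector $s=e^{i\varphi}$, where $|\varphi|<\pi$, and put $\vartheta=\tan(\varphi/2)$. Multiply $\psi$ by a time cutoff of width $R'$. The result $\chi$ satisfies $\|D\chi\|\le C\|\psi\|_*/R'$.

The Green function without a cut is

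$$\mathcal G(t)=\tfrac12(\mathrm{sgn}\,t+\mathrm{sgn}A)e^{-|tA|}.$$

Its symbol has bounded variation, so by M. Riesz's theorem it is uniformly bounded on $\ell^p$ for $2\le p\le4$. Its norm from $\ell^2$ to $\ell^p$ is at most $C|t|^{1/p-1/2}$. Thus $\chi_0=\mathcal G*D\chi$ satisfies $\|\chi_0(t)\|_p\le CR'^{1/p-1}\|\psi\|_*$.

If $\mathsf j$ is the jump of $\chi$ at time zero, then $\chi=\chi_0+\mathcal G\,\mathsf j$. The jump condition becomes

$$(1-i\vartheta\Sigma)\,\mathsf j=2i\vartheta\,1_I\chi_0(0),\qquad\Sigma=1_I(\mathrm{sgn}A)1_I .$$

Since $\Sigma$ is a Hermitian contraction, $1+\vartheta^2\Sigma^2=(1+\vartheta^2/2)(1+E)$ with $\|E\|_{\ell^2}\le\vartheta^2/(2+\vartheta^2)$. By Riesz–Thorin, $\|E\|_{\ell^p}$ stays uniformly below $1$ for $2\le p\le p_n$, where $p_n>2$. So $1-i\vartheta\Sigma$ has a uniformly bounded inverse on $\ell^p$, and

$$\sup_t\|\psi(t)\|_p\le CR'^{1/p-1}\|\psi\|_* .\tag{9}$$

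This argument works for any $R'\le L_t/4$. Hölder's inequality gives $\|\psi\|_B\le Cb^{1/p_n-1}\|\psi\|_*$, which proves (b).

**(c)** The involution $U_Z$ commutes with the jump, so $\mathrm{Re}\langle U_Z\psi,\partial_t\psi\rangle=0$. Therefore

$$\mathrm{Re}\langle U_Z\psi,D\psi\rangle=4m\|\psi\|^2+\tfrac14(1-m)\|A_0\psi\|^2 .\tag{10}$$

(A related gauge-independent bound is known for the Kac–Ward operator [21].) It follows that $\|A_0\psi\|^2+\|\partial_t\psi\|^2\le C\|\psi\|_*^2/R'$.

Suppose exactly one of the indices $a,a+2$ lies in the cut. The values of $\psi_{a+2}-\psi_a$ at $0^+$ and $0^-$ then determine both fields at time zero. The Sobolev inequality in time gives

$$|\psi_a(0)|+|\psi_{a+2}(0)|\le CR'^{-1/2}\|\psi\|_* .\tag{11}$$

We next construct the singular mode for the cut $\{a\ge1\}$. Put $k_*=1-1/R'$ and $\Omega=2|1-k_*z|$ for $|z|=1$. Define $u$ by

$$\sum_ju_{2j}z^j=\frac{-i\,e^{-|t|\Omega}}{\sqrt{1-k_*/z}},\qquad\sum_ju_{2j+1}z^j=\frac{\mathrm{sgn}(t)\,e^{-|t|\Omega}}{\sqrt{1-k_*z}} .$$

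At $t=0$ the first series has only nonpositive powers and the second only nonnegative powers. Hence $u$ satisfies the jump condition, and $u_1(0^+)=1$. Substitution gives $(\partial_t+2U_X+2k_*U_Z)u=0$. Since $\Omega\asymp|\arg z|+1/R'$, Parseval's identity yields

$$\|u\|_*^2\le C\oint\Omega^{-2}\le CR',\qquad\|u\|_B^2\le C\oint\Omega^{-1}\min(R,\Omega^{-1})\le CR\ln b .\tag{12}$$

Cut $u$ off smoothly at distance $2R'$ to obtain $u^{(1)}$. Reflect it to obtain $u^{(2)}$ at the other branch point, normalized by $u^{(2)}_{2r}(0^+)=1$. The cutoff preserves (12). Now set

$$\psi'=\psi-\psi_1(0^+)u^{(1)}-\psi_{2r}(0^+)u^{(2)} .$$

By (11) and (12), $\|\psi'\|_*\le C\|\psi\|_*$. In $\|(\partial_t+A_0)\psi'\|^2$, the cross term comes only from the bonds $(0,1)$ and $(2r,2r+1)$ at time zero. It vanishes because $\psi'_1(0)=\psi'_{2r}(0)=0$. Consequently

$$\|\partial_t\psi'\|+\|A_0\psi'\|\le C\|\psi\|_*/R' .$$

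Apply the two-dimensional Gagliardo–Nirenberg inequality to $|\psi'|$ on each sublattice. It gives $\|\psi'\|_8\le CR'^{-3/4}\|\psi\|_*$, and so $\|\psi'\|_B\le Cb^{-3/4}\|\psi\|_*$. This proves the bound with $b^{-1/6}$.

Take $\Theta_1(\phi)=(Q\phi)_1(0^+)$ and $\Theta_2(\phi)=(Q\phi)_{2r}(0^+)$. Their contributions are bounded by (12) and by (11), applied with exponential weights. ∎

Since $\Theta_a^2=0$, at most two legs of any monomial can be large. In every background we therefore have

$$\|W\circ Q\|\le C_b\|W\|',\tag{13}$$

even with the output weight $e^{\kappa T/R'}$. Replacing one leg at a time gives the analogous bound for a change of $Q$.

***Results –*** We first locate the transition by tuning the flow on the plane. Put $\theta=\min(\theta_1,\frac1{10})$.

**Proposition 4.** *For small $|m|$ there is a real $x(m)=O(\epsilon)$ such that $\|W_l\|\le C_b\epsilon R_l^{-\theta}$ on the plane whenever $|m|R_l\le\mu$. Moreover, $|x(m)-x(0)|\le C_b\epsilon|m|$.*

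*Proof.* The bare potential is translation invariant. By (3), it is also invariant under three transformations:

- the reflection $\psi_a\to(-1)^a\psi_{1-a}$;
- time reversal combined with $\psi_a\to i(-1)^a\psi_a$, which transposes the $O_a$;
- complex conjugation combined with $\psi_a\to(-1)^a\psi_a$.

The step (8) preserves these symmetries. Write the quadratic part of $W$ as $-\frac12\psi\cdot\mathsf M\psi$, and place $\psi_a$ at position $a/2$. Time reversal leaves only the mass term, the hopping term and the two diagonal time derivatives at first order in momentum. Reflection equates the last two. Hence

$$\mathsf M(p)=(m_1\partial_mA+m_2A_0+m_3\partial_t)(p)+O(|p|^2),$$

and conjugation makes the $m_i$ real. Define $\mathcal LW=h^2(Rm_1,m_2,m_3)$, so that $|\mathcal LW|\le C\|W\|$.

Let $Q_0$ be $Q$ at $m=0$ and let $\mathsf L=\mathrm{diag}(b,1,1)$. We claim that

$$\mathcal L(W\circ Q_0)=\mathsf L\,\mathcal LW,\qquad\|W\circ Q_0\|\le Cb^{-1}\|W\|+Cb|\mathcal LW| .\tag{14}$$

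The identity holds because $Q_0(p)=1+O(|p|^2)$. For the bound, consider each degree separately.

- In degree $k\ge6$, Lemma 3(a) gives the factor $Ckb^2(Cb^{-1/2})^k\le C/b$.
- In degree four, expand each $Q_0\psi$ about one point of the monomial. The leading term vanishes because the field has only two components. Each remainder gains $C(R+T)/R'$, and the weight in (6) absorbs the powers of $T/R$.
- In degree two, the Taylor remainder of $\mathsf M$ is at most $C\|W\|R|p|^2/h^2$ in a complex strip of width $1/(2R)$. The factors $Q_0$ restrict $|p|$ to order $1/R'$, which gains $1/b$. They also make the block kernels trace class, since $Q_0^{1/2}$ is locally Hilbert–Schmidt.

This proves (14).

Write the full step as $\mathcal R_l(W)=W\circ Q_0+\mathcal E_l^m(W)$. By Lemma 2, (L) and (13), $\mathcal E_l^m$ vanishes at zero and has Lipschitz constant $C_b(h^{-2}+\mu)\le b^{-4}$. Also

$$\|\mathcal E_l^m(W)-\mathcal E_l^0(W)\|\le C_b|m|R_l\|W\| .\tag{15}$$

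The part of $\mathcal LV_{\rm quad}$ linear in $x$ at $m=0$ is $h^2(x_1,x_2+2x_3,2x_3)$. By Lemma 1 and the inverse function theorem, we may parametrize $V$ by $y_0=\mathcal LV$, with Lipschitz constant $C$.

For $l\ge1$, let $\mathcal I_l$ be the right inverse of $\mathcal L$ obtained by multiplying the three displayed operators by $e^{-R_l^2(-\partial_t^2+A_0^2)}$. Its norm is at most $C$. Given a sequence $y_l\in\mathbb R^3$, define

$$W_0=V(y_0),\qquad W_{l+1}=\mathcal R_l(W_l)+\mathcal I_{l+1}\big(y_{l+1}-\mathcal L\mathcal R_l(W_l)\big).$$

This is a true trajectory of (8) exactly when

$$y_{l+1}=\mathsf Ly_l+\mathcal L\mathcal E_l^m(W_l).\tag{16}$$

First take $m=0$. By (14),

$$\|W_{l+1}\|\le Cb^{-1}\|W_l\|+Cb|y_l|+C|y_{l+1}| .$$

For large $\alpha$, the bounds $|y_l|\le b^{-2}\epsilon R_l^{-\theta}$ therefore imply $\|W_l\|\le\epsilon R_l^{-\theta}$. The same estimate holds for differences. The map

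$$y_l\mapsto-\sum_{k\ge l}\mathsf L^{\,l-k-1}\mathcal L\mathcal E_k^0(W_k)$$

preserves this set of sequences and contracts it by $Cb^{-2}$. Its fixed point solves (16) and defines $x(0)$.

For $m\ne0$, subtract this critical trajectory and put $d_l=\epsilon|m|R_l^{1-\theta}$. Solve the first component of (16) backwards, with zero difference at the last allowed scale. Solve the other two forwards, with zero difference at $l=0$. Both sums are dominated by geometric series, since $1<b^{1-\theta}<b$.

By (14), (15) and Lemma 1, differences $|\delta y_l|\le b^{-2}K_*d_l$ give $\|\delta W_l\|\le K_*d_l$ for large $K_*=K_*(b)$. The updated differences are at most $C(b^{-4}K_*+C_b)d_l$. Increasing $K_*$, we again have a contraction. Its fixed point gives both assertions, because $d_l\le\epsilon R_l^{-\theta}$. ∎

Let $J(m)$ be the coupling given by (4) at $x=x(m)$, and define $J_c=J(0)$. For small $\epsilon$ and $m$, the proposition yields

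$$\frac{J(m)/J_c-1}{m}\in[1,3].\tag{17}$$

We now transfer the flow to the torus and insert the cut. If $m\ne0$, let $R_N$ be the largest scale not exceeding $\mu/|m|$, and assume $r\ge1/|m|$. In the replica case, let it be the largest scale not exceeding $L/4$.

**Proposition 5.** *In all three backgrounds, $\|W_l\|\le C_b\epsilon R_l^{-\theta}$ for $l\le N$. For $l<N$,*

$$\sum_B\big|e_l^{\rm cut}(B)-e_l^{\rm flat}(B)\big|\le C_b\epsilon R_l^{-\theta}.$$

*Proof.* We compare the flat torus with the plane, and then a cut torus with the flat torus. Let $\bar W_l$ be the flow in the reference background. In the first comparison put $d(B)=L/4$. In the second let $d(B)$ be the distance to the nearer branch point.

Up to one lattice spacing, the two backgrounds agree on the ball of radius $d(B)$ about $B$, after a signed permutation of the fields on one side of any cut or antiperiodic seam. This identification preserves the vertices (3).

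Use it to copy $\bar W_{\mathbf B}$ whenever $T(\mathbf B)+10R\le\frac14\min_{B\in\mathbf B}d(B)$, and discard the other terms. Call the result $\mathcal T\bar W$. We prove by induction that

$$\Delta_l=W_l-\mathcal T\bar W_l\quad\text{satisfies}\quad\|\Delta_l\|_{w_l}\le C_b\epsilon R_l^{-\theta},\qquad w_l=e^{d/R_l}.\tag{18}$$

Lemma 1 gives this at $l=0$. The difference $\Delta_{l+1}$ has three contributions.

*The linear term $\Delta_l\circ Q$.* In the first comparison, the change of weight gives the factor $Cb^2e^{-(b-1)}$. In the second, $\sum_Bw_l(B)^{-1}\le C$, so the volume factor $b^2$ is absent.

Every monomial has at least two legs. Lemma 3(b) therefore gives the factor $Cb^{-2\theta_1}$ for replicas. For the spin cut, $\Theta_a^2=0$ and Lemma 3(c) give $Cb^{-1/6}\ln b$, except for the quadratic term $\Theta_1\Theta_2$. That term requires $T\ge R'$ and gains $e^{-b/2}$ from (6). In every case the factor is at most $\frac14b^{-\theta}$.

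*The change of $\mathcal N\circ Q$ caused by $\Delta_l$.* By Lemma 2(a) and (13), this is at most $C_bh^{-2}\|\Delta_l\|_{w_l}$. We choose $h$ so that $C_bh^{-2}\le\frac14b^{-\theta}$.

*The difference between stepping $\mathcal T\bar W_l$ and copying $\bar W_{l+1}$.* Fix an output block and write $d$ for its radius. If $d\le1000R'$, use (13). Otherwise, terms of total length above $d/20$, including the lines $Q$, contribute at most $C_b\|\bar W_l\|e^{-4d/R'}$ by Lemmas 2(b) and 3. The remaining terms involve identical monomials inside the ball of radius $d/2$. By (L) and Lemma 2(c), they differ by the same bound.

Altogether,

$$\|\Delta_{l+1}\|_{w_{l+1}}\le\tfrac12b^{-\theta}\|\Delta_l\|_{w_l}+C_b\|\bar W_l\| ,$$

which proves (18). The last two estimates also bound the difference of the constants $e_l(B)$ by $C_b\epsilon R_l^{-\theta}e^{-d(B)/R'}$. Summing over $B$ finishes the proof. ∎

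**The last integration.** From now on, constants may depend on $b$ and $\mu$. Suppose that $\|D^{-1}\|\le CR_N$. Conjugation by $e^\phi$ shows that $D^{-1}$ decays exponentially on the scale $R_N$. The resolvent identity shows that the cut and flat inverses agree, away from the branch points, up to errors with the same type of decay.

Lemma 2 then applies with $\Gamma=D^{-1}$, a small $\kappa_0$, and $\gamma=C/h^2$. The comparison of constants just made applies to this step as well. Summing over all scales gives

$$\frac{\mathcal Z^{\rm cut}}{\mathcal Z^{\rm flat}}\asymp\frac{\mathcal Z^{0,\rm cut}}{\mathcal Z^{0,\rm flat}},\tag{19}$$

uniformly in $m$, $r$, $L$ and large $L_t$. The flat inverse has the required bound by Fourier transformation. It remains to treat each cut.

**Ordered side.** For $m>0$, (10) and its analogue for $D^*$ give $\|D^{-1}\|\le1/(4m)$. So (19) yields

$$G(r)\asymp G_m^0(r)\qquad\text{at }J=J(m),\quad r\ge1/m .\tag{20}$$

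**Disordered side.** For $m<0$ we change the cut before the last integration. With $\Pi=X_1\cdots X_{r-1}$, one has $Z_0Z_r=2i\,\Pi\,\psi_1\psi_{2r}$. Hence

$$\langle Z_0Z_r\rangle_0\,\mathbb E\,e^{W_N}=2i\langle\Pi\rangle_0\,\mathbb E_\Pi\big[\psi_1(0)\psi_{2r}(0)\,e^{W_N}\big],$$

where $\langle\cdot\rangle_0$ refers to $H^0_m$ and $\mathbb E_\Pi$ has the cut $\{2,\dots,2r-1\}$. This cut commutes with $U_X$. Thus (10) holds with $U_X$ and $-m$, and $\|D_\Pi^{-1}\|\le1/(4|m|)$. The factor $\mathbb E_\Pi e^{W_N}$ is compared with the flat one as in (19).

By Gaussian integration by parts, the normalized two-field expectation equals its free value plus a correction. The correction is the quadratic part of $W_N+\mathcal N$, evaluated on the two columns of $D_\Pi^{-1}$ at the inserted fields.

By (11) with $R'=1/|m|$ and duality, each column has exponentially weighted $L^2$ norm at most $C|m|^{-1/2}$. The quadratic kernel has norm at most $CR_N^{-1-\theta}$ and decays on the scale $R_N$. The correction is therefore $O(|m|^\theta e^{-c_0|m|r})$ for some $c_0>0$.

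Kramers–Wannier duality and (K3) give $\langle\Pi\rangle_0=G_{|m|}^0(r-1)\le C|m|^{1/4}$ in infinite volume. We conclude that

$$G(r)\asymp\Big|G_m^0(r)+O\big(|m|^{1/4+\theta}e^{-c_0|m|r}\big)\Big|\qquad\text{at }J=J(m),\quad r\ge1/|m| .\tag{21}$$

**The exponent $\eta$.** By (17) and (K1), the critical correlation at distance $r$ lies between its values at $J(-1/r)$ and $J(1/r)$. By (20), (21) and (K3), both are of order $r^{-1/4}$ for large $r$. Monotonicity in $r$ and $\langle q_0^2\rangle<\infty$ cover the remaining distances. This proves statement 1.

**The exponents $\beta$ and $\nu$.** Letting $r\to\infty$ in (20) gives $M^2\asymp m^{1/4}$.

For $m<0$, (21) and (K3) give $\xi\le C/|m|$. They also bound $G(2r)/G(r)$ below at $r=\lceil1/|m|\rceil$. By (K1) this ratio is at most $e^{-r/\xi}$, so $\xi\asymp1/|m|$.

By (17), every $J$ near $J_c$ lies between $J(\tau/3)$ and $J(\tau)$. Monotonicity in $J$ now proves statements 2 and 3.

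**The central charge.** At $m=0$, antiperiodicity gives $|A|\ge1/L$. Pairing $D\psi$ with $(\mathrm{sgn}A)\psi$ in the replica background yields

$$L^{-1}\|\psi\|^2\le\|\psi\|\,\|D\psi\|+\|\psi(0)\|_2^2 .$$

Use (9) with $p=2$ and with $R'$ a sufficiently large fixed multiple of $L$. The resulting multiple of $\|\psi\|^2$ is absorbed on the left, so $\|D^{-1}\|\le CL$. By (19), $\mathrm{Tr}\,\rho_r^n$ is therefore comparable to its value in the critical Ising chain.

As $L\to\infty$, that value is

$$\prod_{k=-(n-1)/2}^{(n-1)/2}\det\Big[e^{i\pi(k/n)\,\mathrm{sgn}A_0}\Big|_I\Big]^{1/2}.$$

Each determinant is Toeplitz, with two jumps of parameters $\pm k/n$ and $|k/n|<\frac12$. The Fisher–Hartwig theorem [22] makes it asymptotic to a nonzero constant times $r^{-2k^2/n^2}$. Since $\sum_kk^2/n^2=(n-1/n)/12$,

$$\mathrm{Tr}\,\rho_r^n\asymp r^{-(n-1/n)/12}.$$

This is statement 4, and the theorem is proved. ∎

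In a scattering experiment, the relevant observable is the structure factor $\sum_rG(r)$ at the zigzag wave vector. On the linear side, (K1) and statement 1 give $G(2r)\le Cr^{-1/4}e^{-r/\xi}$. Equation (21) gives the matching lower bound up to distances of order $\xi$. The peak therefore grows as $|\tau|^{-3/4}$.

The result has three limits. First, $\alpha_n$ is large and not explicit. With the ionic values of $\mathcal M_i$, deep wells require $\tilde\omega^2<0$, that is, an added transverse barrier, so the small-$g$ window simulated in Ref. [4] is not covered. Second, we cross the transition by varying $J$ at fixed $\alpha$, whereas Ref. [4] varies $\tilde\omega$ at fixed $g$. Third, $c$ is obtained from integer Rényi entropies. For the von Neumann entropy we obtain only the lower bound $S_1\ge S_2=\frac18\ln r+O(1)$.

In summary, for every sufficiently deep double well, the untruncated zigzag Hamiltonian has $\eta=1/4$, $\beta=1/8$, $\nu=1$ and $c=1/2$. The higher oscillator levels shift the critical coupling and change amplitudes by bounded factors. They change no exponent and produce no multiplicative logarithms.
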